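\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Gal}{Gal}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\Aff{\mathbb{A}}
\newcommand\Qbar{\overline{\QQ}}
\newcommand\Zhat{\widehat{\ZZ}}
\newcommand\GT{\widehat{\mathrm{GT}}}
\newcommand\GQ{G_{\QQ}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\eps{\varepsilon}

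\begin{document}

\title[The Grothendieck--Teichm\"uller group]{The Grothendieck--Teichm\"uller group is the absolute Galois group of $\QQ$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the embedding of the absolute Galois group of $\QQ$ into the profinite Grothendieck--Teichm\"uller group furnished by Belyi's theorem is an isomorphism. The proof combines a rigidity theorem for configurations of points on an elliptic curve, a residue formula for inertia groups on a quadric surface, and Belyi's algorithm over a function field.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine which outer automorphisms of the fundamental group of $\PP^1-\{0,1,\infty\}$ come from $\GQ=\Gal(\Qbar/\QQ)$. We first recall how this question arises from Belyi's theorem.

Every curve over $\Qbar$ is a cover of the line with three branch points \cite{Belyi}. Analogues were found for surfaces by Gonz\'alez-Diez \cite{Gon} and for complete intersections of general type by Javanpeykar \cite{Jav}. Much of the interest in such statements comes from one consequence of Belyi's theorem: the map $\GQ\to\Out(\widehat F_2)$ is injective, where $\widehat F_2=\pi_1(\PP^1-\{0,1,\infty\})$ is the free profinite group on two letters $x,y$. Grothendieck \cite{Esq} proposed to describe its image by means of the moduli spaces of curves.

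Drinfeld \cite{Dr} gave a candidate for this image. The \emph{Grothendieck--Teichm\"uller group} $\GT\subset\Out(\widehat F_2)$ consists of the classes of the automorphisms $x\mapsto x^\chi$, $y\mapsto f^{-1}y^\chi f$, where $\chi\in\Zhat^\times$ and $f\in[\widehat F_2,\widehat F_2]$ satisfy
\begin{gather*}
f(x,y)f(y,x)=1,\qquad f(x,y)x^mf(z,x)z^mf(y,z)y^m=1,\\
f(x_{12},x_{23})f(x_{34},x_{45})f(x_{51},x_{12})f(x_{23},x_{34})f(x_{45},x_{51})=1.
\end{gather*}
Here $xyz=1$, $m=(\chi-1)/2$, and the $x_{ij}$ are the standard generators of $\pi_1(M_{0,5})$. Drinfeld and Ihara \cite{Dr,Ih2} showed that $\GQ\subset\GT$, and the question whether equality holds goes back to \cite{Dr,Ih1}. Our main result answers it.

\begin{thm}\label{thm:intro}
Let $\sigma$ be an outer automorphism of $\widehat F_2$. Then the following are equivalent:
\begin{enumerate}
\item $\sigma$ is induced by an element of $\GQ$, and
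\item $\sigma$ lies in $\GT$.
\end{enumerate}
In other words, $\GQ\to\GT$ is an isomorphism.
\end{thm}

Hoshi--Minamide--Mochizuki \cite{HMM} proved that $\Out(\pi_1(M_{0,n}))=\GT\times S_n$ for $n\geq5$. Hence $\Out(\pi_1(M_{0,n}))=\GQ\times S_n$ for $n\geq 5$.

Earlier descriptions of $\GQ$ of this kind require more data. Pop \cite{Pop} and Pop--Topaz \cite{PT} recover $\GQ$ from the fundamental groups of larger categories of varieties, such as complements of line arrangements. Hoshi--Mochizuki--Tsujimura \cite{HMT}, building on \cite{Ts}, single out the conjugacy class of $\GQ$ in $\GT$ by group-theoretic conditions; see \cite{Mo} for a report on further work in progress. Recently $\GT$ was shown to act on the Teichm\"uller tower in all genera \cite{LNS,Sch}, and the Deligne--Drinfeld conjecture, a pro-unipotent counterpart of Theorem \ref{thm:intro}, was proved (see \cite{Wil}). Neither of these two results is used here.

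As in \cite{PT}, line arrangements are central to our approach. A finite set of lines $a_i+b_it$ is a moving configuration of points, and so has a monodromy group in $\pi_1(M_{0,n})$. We show that every $\sigma\in\GT$, after multiplication by an element of $\GQ$, preserves these monodromy groups for all lines over $\Qbar$. A substitution argument extends this from lines to polynomials (Corollary \ref{cor:poly}), and Belyi's algorithm then forces $\sigma=1$.

There are two main difficulties. The first is to treat lines over $\QQ$. We obtain them as limits of the configurations $a_iP+b_iQ$ on an elliptic curve, and we show that the monodromy of such a configuration is determined by its compatibility with a congruence subgroup of $\mathrm{SL}_2(\ZZ)$ (Lemma \ref{lem:rigid}).

The second is to pass from a field $K$ to an extension $K(\alpha)$, as $\sigma$ has no evident action on the conjugates of $\alpha$. We realise these conjugates as the intersection points of two curves on the quadric $z=ty$. A residue formula expresses the sum of these points, in every finite cover, through $K$-rational data. It follows that $\sigma$ permutes them (Lemma \ref{lem:residue}).

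\subsection*{Conventions}
We fix $\Qbar\subset\CC$. Fundamental groups are geometric and profinite, and paths are profinite unless they are described topologically. Paths are composed from right to left. Subgroups are closed, and $\langle\,\cdot\,\rangle$ denotes the closed subgroup generated. Throughout, $\sigma$ is an element of $\GT$ and $\chi\in\Zhat^\times$ is its exponent.

\section{Equivariance results}

We first collect the known facts on which the paper rests. We then show that the action of $\GT$ passes to covers of genus zero. Finally, we set up a method for producing new configurations preserved by $\sigma$ from old ones.

\subsection{Lifts and Dehn twists}

For a finite set $A\subset\PP^1(\CC)$ with $|A|\geq3$, let $\Gamma_A=\pi_1(M_{0,A},[A])$ be the profinite pure mapping class group. A \emph{multitwist} is a product of positive powers of the Dehn twists along all curves of a multicurve. The monodromy of a configuration degenerating over a disc is a multitwist, and the components of the complement of its multicurve correspond to those of the stable limit. We use the following facts.

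\begin{enumerate}[label=(F\arabic*)]
\item The sequence $1\to\pi_1(\PP^1-A,y)\to\Gamma_{A\cup y}\to\Gamma_A\to1$ is exact, and $\Gamma_A$ has trivial centre. The group $\Gamma_{A\cup y}$ acts faithfully on $\pi_1(\PP^1-A,y)$ \cite{As}. In the latter free group, an inertia group is the centraliser of its generator, and inertia groups at different cusps meet trivially.
\item The outer action of $\GQ$ on $\Gamma_A$ extends to $\GT$, compatibly with relabelling and forgetting points \cite{Dr,HS}. For $|A|=4$ this is the defining action. For every multicurve, some representative of $\sigma$ raises all of its Dehn twists to the power $\chi$; see \cite[Theorem 2.3]{LNS}.
\item The centraliser $Z(T)$ of a multitwist $T$ is the closure of the stabiliser of its multicurve. It is an extension of the product of the groups $\Gamma$ of the components by the \emph{twist group}, generated by the twists along the curves \cite[Corollary 6.2]{BZ}. (In genus zero the procongruence and profinite completions agree \cite{As}.) In particular, the centraliser in $\pi_1(\PP^1-A,y)$ of a multitwist of $\Gamma_{A\cup y}$ is the fundamental group of the component containing $y$.
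\end{enumerate}
The group $\Gamma_A^{\mathrm{ab}}$ is a free $\Zhat$-module, detected by the winding numbers of cross-ratios. Every twist group injects into it, and $\sigma$ acts on it by $\chi$.

Let $\cE_A$ be the extension of $\GT$ by $\Gamma_A$ defined by (F2). An element of $\cE_A$ above $\sigma$ is a \emph{lift} of $\sigma$. Thus a lift of $\sigma$ is the same as an automorphism of $\Gamma_A$ representing $\sigma$. For $A'\subset A$ there is a restriction map $\cE_A\to\cE_{A'}$, written $e\mapsto e_{A'}$.

An inertia generator of $\pi_1(\PP^1-A,y)$ is a Dehn twist whose centraliser maps onto $\Gamma_A$. Hence a lift in $\cE_{A\cup y}$ sends it to a $\pi_1(\PP^1-A,y)$-conjugate of its $\chi$-th power. We say that lifts \emph{fix the cusps}.

\begin{lem}\label{lem:twist}
Let $T\in\Gamma_A$ be a multitwist, and let $e$ be a lift of $\sigma$ normalising $\langle T\rangle$.
\begin{enumerate}[label=(\alph*)]
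\item The lift $e$ raises the twist along each curve of $T$ to the power $\chi$.
\item Its outer action on $\pi_1(\PP^1-A)$ preserves the conjugacy class of the fundamental group of each component.
\item Let $A',A''\subset A$ agree outside some disjoint discs bounded by curves of $T$, and have one point in each of these discs. Identify $\Gamma_{A'}$ with $\Gamma_{A''}$ by moving the points inside the discs. Then $e_{A'}=e_{A''}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e_0$ be a lift as in (F2). Then $ee_0^{-1}\in\Gamma_A$ normalises $\langle T\rangle$, which injects into $\Gamma_A^{\mathrm{ab}}$. So it lies in $Z(T)$, and (a) follows from (F3).

For (b), add a point $y$ to the component and choose $e_0$ in $\cE_{A\cup y}$. The centraliser of $T$ in $\Gamma_{A\cup y}$ maps onto that in $\Gamma_A$. Hence $e$ extends to an element of $\cE_{A\cup y}$ normalising $\langle T\rangle$, and (F3) applies.

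In (c), the two forgetful maps agree on $Z(T)$ and are surjective there. As $e$ normalises $Z(T)$, the two restrictions are the same automorphism.
\end{proof}

\subsection{Finite covers}

The next lemma is close to the tripod synchronisation of Hoshi--Mochizuki \cite{HM} and the combinatorial Belyi cuspidalisation of Tsujimura \cite{Ts}. The idea of using configuration spaces comes from these works.

\begin{lem}\label{lem:cover}
Let $f:\PP^1\to\PP^1$ be finite and \'etale over $Y=\PP^1-B$, where $B$ is finite and $|B|\geq3$. Put $A=f^{-1}(B)$ and $X=\PP^1-A$, and let $x\in X$, $y=f(x)$. Let $e\in\cE_{B\cup y}$ be a lift of $\sigma$ which normalises $\pi_1(X,x)$ and fixes its cusps. Then a unique lift $f^*e\in\cE_{A\cup x}$ of $\sigma$ induces the same automorphism of $\pi_1(X,x)$.
\end{lem}

\begin{proof}
Uniqueness follows from (F1). Write $A=\{a_1,\dots,a_n\}$, and let $\Pi(X)$, $\Pi(Y)$ be the fundamental groups of the spaces of $n$ distinct ordered points. Choose $y_1=y,y_2,\dots,y_n$ in a small disc, and let $x_i$ be their preimages near $x$. Let $T$ be the twist around the disc and $P$ its pure braid group. By (F3), $P$ is the kernel of the surjection $Z(T)\to\Gamma_{B\cup y}$.

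By (F2) we can therefore extend $e$ to a lift $\tilde e$ on $B\cup\{y_1,\dots,y_n\}$ normalising $\langle T\rangle$, and hence $P$. It restricts to $e$ on each $B\cup y_i$, by Lemma \ref{lem:twist}(c). So it normalises the preimage $\Pi'\subset\Pi(Y)$ of $\pi_1(X)^n$. This is the fundamental group of the space of $(x_i)\in X^n$ with the $f(x_i)$ distinct.

The lift $\tilde e$ permutes the inertia groups of $\Pi'$ lying over $y_i=y_j$. Those of the diagonal $x_i=x_j$ are the conjugates of $\langle t_{ij}\rangle$, for a twist $t_{ij}\in P$. By (F2), $\tilde e$ differs by an element of $Z(T)$ from a lift normalising $\langle t_{ij}\rangle$, and $Z(T)$ acts on $P$ by inner automorphisms. Thus $\tilde e$ preserves the diagonal inertia groups, and so also the others. The latter generate the kernel of $\Pi'\to\Pi(X)$. We obtain an automorphism $\theta$ of $\Pi(X)$. It preserves $P$ and the kernel of forgetting any one point. Since $e$ fixes the cusps of $X$, it also preserves the class of inertia groups along each divisor $x_i=a_j$.

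For $1\leq j\leq n$, let $p_j:\Pi(X)\to\pi_1(M_{0,n+1})$ be given by the configuration
\[(a_1,\dots,a_j,x_{j+1},\dots,x_n,x_1).\]
We claim that $p_j$ intertwines $\theta$ with a lift of $\sigma$. The case $j=n$ proves the lemma.

The kernel of $p_1$ is normally generated by $T$ and by inertia groups along the divisors $x_i=a_j$ with $j\neq1$, so it is $\theta$-stable. On $P$ the map $p_1$ is surjective and agrees with the map forgetting all points of $B$ but one. This proves the claim for $j=1$.

Assume the claim for $j-1$. After composing with an inner automorphism, $\theta$ normalises the group generated by a twist around $\{x_j,a_j\}$, and so also its centraliser $Z$ in $\Pi(X)$. By (F3), $p_{j-1}$ and $p_j$ agree on $Z$. Moreover, $p_j$ factors through the quotient forgetting $x_j$, and $Z$ maps onto this quotient. The claim for $j$ follows.
\end{proof}

By uniqueness, $e\mapsto f^*e$ is a continuous homomorphism, and it sends a mapping class to its lift to the cover.

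\subsection{Markings and towers}

Let $k\subset\Qbar$ be a field. A \emph{marking} of $\sigma$ over $k$ is a system $e=(e_A)$ of lifts, indexed by the finite sets $A\subset\PP^1(k)$ and compatible with restriction. A path $\gamma$ in $M_{0,n}$ between two configurations $a,a'$ in $\PP^1(k)$ identifies $\cE_a$ with $\cE_{a'}$. So
\[e\gamma:=e_{a'}\,\gamma\,e_a^{-1}\]
is again a path from $a$ to $a'$. This action respects composition and forgetting points.

A \emph{family} on a variety $W$ is a finite set $\cA$ of at least two regular functions with pairwise distinct values everywhere. Adjoining $\infty$ gives a map from $W$ to a space $M_{0,n}$, also denoted by $\cA$. Put
\[W[\cA]=\{(w,s)\in W\times\Aff^1: s\notin\cA(w)\}.\]
By (F1), a path in $W[\cA]$ is the same as a path in $W$ and a path in $M_{0,n+1}$ with equal images in $M_{0,n}$.

Given a marking, we define \emph{towers} inductively. A tower is a $k$-variety with an action of $e$ on the paths between its $k$-points. The point is a tower. A family $\cA$ over $k$ on a tower $W$ is \emph{equivariant} if $e(\cA\gamma)=\cA(e\gamma)$ for all such paths $\gamma$. In that case $W[\cA]$ is a tower, for the unique action which commutes with the projection to $W$ and makes $\cA\cup\{s\}$ equivariant.

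In particular $\Aff^1-A$ is a tower for every finite $A\subset k$ with $|A|\geq2$. The inclusion of a fibre of $W[\cA]$ over a $k$-point commutes with $e$. So do the open immersions obtained by enlarging the families which define a tower.

\begin{defn}
For a finite set $\cA\subset\Qbar[t]$, let $\Mon(\cA)$ be the image in $\pi_1(M_{0,n})$ of the fundamental group of the open subset of $\Aff^1$ on which $\cA$ is a family. A set $\Lambda\subset\Qbar[t]$ is \emph{$\sigma$-stable} if, for every finite $\cA\subset\Lambda$, some lift of $\sigma$ normalises $\Mon(\cA)$. A set $\Lambda\subset k[t]$ is \emph{split} if all its non-zero differences have all their roots in $k$.
\end{defn}

\begin{rem}\label{rem:compact}
For finite $\cA$, the elements $\sigma$ for which $\cA$ is $\sigma$-stable form a closed subgroup of $\GT$, which shrinks as $\cA$ grows. By compactness, to find $\tau\in\GQ$ such that $\Lambda$ is $\tau\sigma$-stable, it suffices to find one for each finite subset of $\Lambda$.
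\end{rem}

\begin{lem}\label{lem:marking}
Let $\Lambda\subset k[t]$ be split and $\sigma$-stable, and suppose that it contains $k$ and $t$. Then $\sigma$ has a marking over $k$ for which every finite $\cA\subset\Lambda$ is equivariant on every tower $\Aff^1-A$ on which it is a family.
\end{lem}

\begin{proof}
Take a transcendental base point $t_*$, and put $\Pi=\varprojlim_{A\subset k}\pi_1(\Aff^1-A,t_*)$. By compactness there is a compatible system $\tilde e=(\tilde e_\cA)$ of lifts at $t_*$ normalising all the groups $\Mon(\cA)$. Let $e$ be its restriction to the constants. The families $A\cup\{t\}$ detect all of $\Pi$. So $\tilde e$ induces an automorphism $\theta$ of $\Pi$ which fixes the cusps and satisfies $\tilde e_\cA\cA(g)\tilde e_\cA^{-1}=\cA(\theta g)$.

For $a\in k$, choose a topological path $\gamma_a$ from $t_*$ to $a$ which otherwise avoids $k$. Choose $g_a\in\Pi$ such that $g_a\tilde e$ normalises the inertia group at $a$ defined by $\gamma_a$. Suppose that the values of $\cA$ at $a$ are distinct. In the union of $\cA$ and the constants $\cA(a)$, the monodromy around $a$ is a multitwist about the pairs $\{p(t),p(a)\}$, for $p\in\cA$ non-constant. Since $g_a$ acts trivially on constants, Lemma \ref{lem:twist}(c) gives
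\[e_{\cA(a)}=\cA(\gamma_ag_a)\,\tilde e_\cA\,\cA(\gamma_a)^{-1}.\]
Thus, for a path $\gamma$ from $a$ to $b$ in $\Aff^1-A$,
\[e(\cA\gamma)=\cA(\gamma'),\qquad \gamma'=\gamma_bg_b\,\theta(\gamma_b^{-1}\gamma\gamma_a)\,(\gamma_ag_a)^{-1}.\]
The path $\gamma'$ does not depend on $\cA$. Taking $\cA=A\cup\{t\}$ shows that $\gamma'=e\gamma$.
\end{proof}

\subsection{Substitution}

A \emph{generic pair} in a finite set of lines $a_i+b_is$ consists of two of them such that every other line crosses each of the two at a value of $s$ where no other crossing occurs.

\begin{lem}\label{lem:fibre}
Let $W[\cA]$ be a tower, and let $\cF$ be a family on it of degree at most one in $s$. Suppose that $\cF$ is equivariant on each fibre over a $k$-point of $W$, and has a generic pair on some fibre. Then $\cF$ is equivariant.
\end{lem}

\begin{proof}
We first show that the monodromy group of $\cF$ on a fibre has trivial centraliser. These groups are all conjugate, so we may use a fibre with a generic pair $\ell_1,\ell_2$. Let $z$ be in the centraliser. Its restriction to $\{\ell_1,\ell_2,\infty\}$ is trivial. Add the other lines $\ell$ one at a time. If $z$ is trivial before $\ell$ is added, then afterwards it lies in the free group in which $\ell$ moves. It commutes with inertia generators at $\ell_1$ and at $\ell_2$, as these are the monodromies around the two crossings. So it is trivial by (F1).

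Now let $\gamma$ be a path between $k$-points and $u$ a loop in the fibre at its origin. Then $\gamma u\gamma^{-1}$ is a loop in the fibre at its end. Equivariance on both fibres gives
\[e(\cF\gamma)\,\cF(eu)\,e(\cF\gamma)^{-1}=\cF(e\gamma)\,\cF(eu)\,\cF(e\gamma)^{-1}.\]
As $u$ is arbitrary, $e(\cF\gamma)=\cF(e\gamma)$.
\end{proof}

\begin{lem}\label{lem:subst}
Let $\Lambda$ be as in Lemma \ref{lem:marking}, let $p\in\Lambda$, and let $\cF=\{a_i+b_is\}$ be a finite subset of $k[t][s]$. Assume that
\begin{enumerate}
\item each non-zero difference of elements of $\cF$ is of the form $u$ or $u\cdot(s-r)$, where $u\in k[t]$ has its roots in $k$ and $r\in\Lambda-\{p\}$;
\item $a_i(c)+b_i(c)t\in\Lambda$ for all $i$ and all $c\in k$;
\item $\cF$ has a generic pair for general $t$.
\end{enumerate}
Then $\{a_i+b_ip\}$ is $\sigma$-stable.
\end{lem}

\begin{proof}
Use the marking of Lemma \ref{lem:marking}. Let $\cA\subset\Lambda-\{p\}$ be finite and contain all $r$. Let $W\subset\Aff^1$ be a tower on which $\cA\cup\{p\}$ is a family and no $u$ vanishes. By Lemma \ref{lem:fibre}, $\cF$ is equivariant on $W[\cA]$. The section $s=p$ commutes with $e$, because $\cA\cup\{p\}$ is equivariant. So $\{a_i+b_ip\}$ is equivariant on $W$, and $e$ normalises its monodromy group.
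\end{proof}

\begin{cor}\label{cor:span}
Let $K\subset k$ be a subfield, and let $V\subset k[t]$ be a $K$-subspace containing $k+Kt$. If $V\cup\{p\}$ is split and $\sigma$-stable, then $V+Kp$ is $\sigma$-stable.
\end{cor}

\begin{proof}
We may assume $p\notin V$. Apply Lemma \ref{lem:subst} to a finite subset of $V+Ks$, enlarged by two general lines over $K$.
\end{proof}

\begin{cor}\label{cor:poly}
Let $d\geq1$, and let $K\subset\Qbar$ be a field over which all polynomials of degree at most $d$ split.
\begin{enumerate}[label=(\alph*)]
\item If $K+Kt$ is $\sigma$-stable, then so is the space $K[t]_{\leq d}$ of polynomials of degree at most $d$.
\item Let $L=K(\alpha)$ have degree $d+1$. If $(L+Kt)\cup\{\alpha t\}$ is $\sigma$-stable, then so is $L+Lt$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) Let $2\leq j\leq d$, and suppose that $\Lambda=K[t]_{\leq j-1}$ is $\sigma$-stable. Given finitely many distinct $v_i\in\Lambda$, write $t^j-v_i=(t-c_i)q_i$ with $c_i\in K$, and put
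\[\cF=\{t^j+ts\}\cup\{v_i+c_is\}.\]
The differences are $(t-c_i)(s+q_i)$ and $v_i-v_l+(c_i-c_l)s$. We get a generic pair by including two polynomials $v_i=c_i^j+\kappa_i(t-c_i)$ with general $c_i,\kappa_i\in K$. Lemma \ref{lem:subst}, with $p=0$, shows that $\Lambda\cup\{t^j\}$ is $\sigma$-stable. By Corollary \ref{cor:span}, so is $K[t]_{\leq j}$.

(b) Put $\Lambda_j=L+(K+K\alpha+\dots+K\alpha^j)t$. By Corollary \ref{cor:span}, $\Lambda_1$ is $\sigma$-stable. Let $2\leq j\leq d$ and suppose that $\Lambda_{j-1}$ is $\sigma$-stable. Take finitely many distinct lines $a_i+v_i(\alpha)t$ with $a_i\in L$ and $v_i\in K[t]_{\leq j-1}$. With $c_i,q_i$ as above, put
\[\cF=\{\alpha^jt+\alpha s\}\cup\{a_i+v_i(\alpha)t+c_is\}.\]
The differences with the first element are $(\alpha-c_i)(s+q_i(\alpha)t)-a_i$. So all crossings lie in $\Lambda_{j-1}-\{0\}$. The slopes in $s$ lie in $K+K\alpha$, and two lines with general $a_i,c_i$ and $v_i=c_i^j$ form a generic pair. As before, Lemma \ref{lem:subst} and Corollary \ref{cor:span} show that $\Lambda_j$ is $\sigma$-stable.
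\end{proof}

\section{Lines defined over $\QQ$}

The goal of this section is the following theorem.

\begin{thm}\label{thm:Q}
For every $\sigma\in\GT$ there is $\tau\in\GQ$ such that $\QQ+\QQ t$ is $\tau\sigma$-stable.
\end{thm}

Let $E$ be an elliptic curve over $\QQ$ with rational $2$-torsion, and identify $E(\CC)$ with $\RR^2/\ZZ^2$. Let $x:E\to\PP^1$ be the quotient by $\pm1$. Put $B=x(E[2])$, and choose a rational point $y\notin B$.

The quotient of $\pi_1(\PP^1-B,y)$ by the squares of the inertia generators is $\Zhat^2\rtimes\{\pm1\}$. Its involutions correspond to the points of $\frac12\Zhat^2$. So $\cE_{B\cup y}$ acts on $\frac12\Zhat^2$ by affine maps which are trivial modulo $\Zhat^2$. The group $\Gamma_{B\cup y}$ induces all such maps of determinant one, and the Galois action realises every determinant. After multiplying $\sigma$ by an element of $\GQ$, we may therefore assume that $\sigma$ has a lift $e\in\cE_{B\cup y}$ acting trivially.

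Let $\cH_N\subset\cE_{B\cup y}$ be the subgroup acting trivially on $\frac12\Zhat^2/N\Zhat^2$. This is the set of cusps of the cover $x\circ[N]:E-E[2N]\to\PP^1-B$. The group $\cH_N$ contains $e$, and it has two actions.

First, for $m\mid2N$ it acts on the paths in $E-E[m]$ between points of $E[2N]$. Indeed, it acts on $\pi_1(E-E[2N])$ fixing the cusps, and hence on the points above $E[2N]-E[m]$ in the universal cover of $E-E[m]$.

Second, Lemma \ref{lem:cover}, applied to the self-map of $\PP^1$ induced by $[N]$, gives a homomorphism $\cH_N\to\cE_{x(E[2N])}$ over $\GT$. So $\cH_N$ acts on the paths in $M_{0,n}$ between configurations in $x(E[2N])$.

The mapping classes are dense in the normal subgroup $\cH_N^0=\cH_N\cap\Gamma_{B\cup y}$. In both cases they act through the linear action on $E$ of the principal congruence subgroup $\Gamma(2N)\subset\mathrm{SL}_2(\ZZ)$, and all elements of $\Gamma(2N)$ occur.

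\subsection{Rigidity of elliptic configurations}

A \emph{form} is a non-constant map $E^r\to E$ of the shape $\sum a_iP_i+R$, with $a_i\in\ZZ$ and $R$ torsion. Let $\Psi$ be a finite set of forms, and let $W\subset E^r$ be the locus where none of them vanishes. Let $\xi_1,\dots,\xi_n$ be forms such that $\Psi$ contains all $2\xi_i$ and all $\xi_i\pm\xi_j$ with $i\neq j$. We get a map
\[\varphi=(B,x\circ\xi_1,\dots,x\circ\xi_n):W\to M_{0,n+4}.\]

Let $v\in\{(1,0),(0,1),(1,1)\}$. A point $w$ is \emph{$v$-regular} if $\det(v,\psi(w))\neq0$ in $\RR/\ZZ$ for all $\psi\in\Psi$. It is \emph{regular} if this holds for two of the three vectors. A \emph{short path} is a straight segment along which this holds for the same two vectors.

The regular points form an open subset of $W$ whose complement lies in finitely many real submanifolds of codimension two. Torsion points are dense. Hence every finite set of regular torsion points lies in a finite set $S$ of regular torsion points such that short paths generate the fundamental groupoid $\pi_1(W,S)$. We call such a set $S$ \emph{sufficient}.

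\begin{lem}\label{lem:rigid}
Let $S$ be sufficient, and let $2N$ kill $S$ and the constant terms of all the forms. Suppose that $\cH_N$ acts continuously on $\pi_1(W,S)$, fixing $S$, and that the mapping classes act through $\Gamma(2N)$ as above. Then $\varphi$ commutes with $\cH_N$.
\end{lem}

\begin{proof}
Clearly $\varphi$ commutes with $\cH_N^0$. As this subgroup is normal, so does the functor $\varphi'=g^{-1}\circ\varphi\circ g$, for any $g\in\cH_N$. It suffices to show that $\varphi'(\gamma)=\varphi(\gamma)$ for a short path $\gamma$ from $w$ to $w'$.

Suppose that $\gamma$ is $v$-regular, and consider the shear $b(P)=P\pm2N\det(v,P)v$ in $\Gamma(2N)$. The level sets of $\pm\det(v,\cdot)$ foliate the sphere $E/\pm1$ by circles, between two arcs which each join two points of $B$. The $n$ points $x(\xi_i(w))$ lie on distinct circles. With the right sign, $b$ therefore acts on $\varphi(w)$ as a multitwist $T$ along $n+1$ circles, which form a pants decomposition. By (F3), $Z(T)$ is the twist group. The same holds for the multitwist $T'$ by which $b$ acts on $\varphi(w')$.

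Translating coordinates in the direction $v$ preserves $v$-regularity. Hence $b(\gamma)=\gamma u$, where $u$ is a straight loop at $w$ whose coordinates move in the direction $v$. We have $b(u)=u$, so $\varphi(u)$ and $\varphi'(u)$ lie in $Z(T)$. Applying the two functors to $b(\gamma)=\gamma u$ gives
\[\varphi(\gamma)^{-1}T'\varphi(\gamma)=\varphi(u)T,\qquad \varphi'(\gamma)^{-1}T'\varphi'(\gamma)=\varphi'(u)T.\]
The right-hand sides are conjugate and lie in a twist group, which injects into the abelianisation. So they are equal. Thus $\delta=\varphi'(\gamma)\varphi(\gamma)^{-1}$ lies in the twist group $Z(T')$.

This holds for two vectors $v$, and it remains to see that the two twist groups meet trivially. Label $B$ by $1,\dots,4$, and forget all but one of the other points. The two groups map to groups generated by twists $t_{12},t_{34}$ and $t_{13},t_{24}$ around pairs of points of $B$. These four twists are linearly independent in $H_1(M_{0,5},\QQ)$, where the only relations are $\sum_jt_{ij}=0$. If $k_0,\dots,k_n$ are the exponents of $\delta$ along the consecutive circles for one $v$, we find $k_0+\dots+k_{i-1}=k_i+\dots+k_n=0$ for $1\leq i\leq n$. So $\delta=1$.
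\end{proof}

\subsection{Proof of Theorem \ref{thm:Q}}

Take finitely many distinct lines $a_i+b_it$ over $\QQ$. Scaling them and adding a common line does not change the map to moduli, so we may assume that the $a_i,b_i$ are positive integers. Let $R\in E$ have order three, and put $\xi_i=a_iP+b_iQ+R$. Consider
\begin{gather*}
W_1=E-E[M],\qquad W_1'=E-E[2m],\\
W_2=\{(P,Q)\in W_1\times W_1': mQ\neq\pm jP\text{ for }1\leq j\leq l\}.
\end{gather*}
The vanishing of $2\xi_i$ or $\xi_i\pm\xi_j$ implies $3(aP+bQ)=0$ for one of finitely many non-zero vectors $(a,b)$. Choose $m$ sufficiently divisible, then $l$ large, and then $M$ sufficiently divisible. Then the configurations
\[\varphi_1=(B,x(P),\dots,x(lP)),\qquad\varphi_1'=(B,x(mQ)),\qquad\varphi_2=(B,(x\circ\xi_i)_i)\]
consist of distinct points on $W_1$, $W_1'$ and $W_2$ respectively.

Include the forms for $W_1$ and $W_1'$ among those for $W_2$. Choose a sufficient set in $W_2$, then sufficient sets in $W_1$ and $W_1'$ containing its projections, and then $N$ sufficiently divisible. By Lemma \ref{lem:rigid}, $\varphi_1$ and $\varphi_1'$ commute with $\cH_N$.

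The surface $W_2$ is obtained from the universal curve over $\varphi_1$ by pulling back the finite \'etale cover $W_1'\to\PP^1-B$. So a path in $W_2$ is a triple of paths in $W_1$, $W_1'$ and $M_{0,l+5}$ with compatible images in $M_{0,l+4}$ and $M_{0,5}$. Hence $\cH_N$ acts on the paths in $W_2$, and $\varphi_2$ commutes with $\cH_N$ by Lemma \ref{lem:rigid}. In particular, $e$ gives an automorphism $\theta$ of $\pi_1(W_2)$ which $\varphi_2$ intertwines with a lift of $\sigma$. This remains true after moving the base point or composing $\theta$ with an inner automorphism.

Take a base point with $P$ and $Q$ close to $0$. Since $e$ fixes the cusps of $W_1$, we may assume that $\theta$ normalises the inertia group at $P=0$ in $\pi_1(W_1)$. Under $\varphi_1$, its generator is the square of the twist around a small disc $\Delta$ containing $x(0),x(P),\dots,x(lP)$. By Lemma \ref{lem:twist}(b), the conjugacy class of the fundamental group of this punctured disc is preserved.

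The preimage of $\Delta$ in the fibre of $W_2\to W_1$ consists of one punctured disc around each point of $E[m]$. So $\theta$ permutes the conjugacy classes of their fundamental groups. These groups map onto inertia groups at distinct cusps of $W_1'$, and $e$ fixes the cusps of $W_1'$. We may thus assume that $\theta$ normalises the fundamental group $H$ of the punctured disc around $Q=0$.

On this disc write $Q=tP$, in a linear coordinate on $E$. The map $x$ is a local isomorphism at $R$. So the points $x(R+(a_i+b_it)P)$, together with one point of $B$, have the same monodromy as the points $a_i+b_it$ together with $\infty$. The disc contains all crossings of the lines, by the choice of $l$. Hence $H$ maps onto $\Mon(\{a_i+b_it\})$, which is therefore normalised by a lift of $\sigma$. \qed

\section{Lines defined over $\Qbar$}

In this section we enlarge the field of definition.

\begin{thm}\label{thm:root}
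Let $d\geq1$, and let $K\subset\Qbar$ be a field over which all polynomials of degree at most $d$ split. Let $L=K(\alpha)$ have degree $d+1$. If $K+Kt$ is $\sigma$-stable, then $L+Lt$ is $\tau\sigma$-stable for some $\tau\in\GQ$.
\end{thm}

Put $V=K[t]_{\leq d}$ and $V'=K[t]_{\leq d-1}$. Let $t^{d+1}-\lambda$, with $\lambda\in V$, be the minimal polynomial of $\alpha$, and let $\alpha_1=\alpha,\dots,\alpha_{d+1}$ be its roots. By Corollary \ref{cor:poly}(a) and Lemma \ref{lem:marking}, we can fix a marking $e$ over $K$ for which all finite subsets of $V$ are equivariant.

\subsection{The quadric}

We consider towers
\[B=\Aff^1-A,\qquad X=B[\cA_1],\qquad Y=X[\cA_2]\]
with coordinates $t,y,z$, where $\cA_1\subset V$ and $\cA_2\subset V+Ky$. Any finite subset of $V+Ky$ is equivariant on $X$ if $\cA_1$, and then $A$, are large enough. To see this, add two general lines in $y$ over $K$, put the crossings in $\cA_1$, and apply Lemma \ref{lem:fibre}. In the same way, any finite subset of $V+Ky+Kz$ is equivariant on $Y$ if $\cA_2$, $\cA_1$ and $A$ are large enough, in this order.

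Let $C\subset K$ be the set of coefficients of $y$ in $\cA_2$. We always assume
\[\{0,1\}\subset C\subset A,\qquad\{0,1,t^d\}\subset\cA_1,\qquad\{1,\lambda\}\cup Cy\subset\cA_2.\]
Let $F=\ker(\pi_1X\to\pi_1B)$ and $N=\ker(\pi_1Y\to\pi_1X)$ be the fundamental groups of the fibres. Each inertia group of $N$ has a \emph{type} in $\cA_2\cup\{\infty\}$.

Let $S\subset Y$ be the surface $z=ty$, and let $G$ be the image of $\pi_1S$ in $\pi_1Y$. The projection identifies $S$ with the complement in $X$ of the curves $ty=a$, for $a\in\cA_2$. The meridians of these curves are inertia generators of $N$. Hence $G$ maps onto $\pi_1X$, and
\begin{equation}\label{eq:G0}
G_0=G\cap N\ \text{ is generated by inertia groups of }N.
\end{equation}

The tower is \emph{adapted} to $h\in V'$ if $h\in\cA_1$ and $th+\kappa(y-h)\in\cA_2$ for all $\kappa\in C$. Every tower can be enlarged to one adapted to $h$. Then
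\[\rho_h=\frac{z-th}{y-h}:Y\to\Aff^1-C\]
is a morphism, and it equals $t$ on $S$. Every tower is adapted to $0$. We also regard it as adapted to $\infty$, with $\rho_\infty=\rho_0$. Let $m_h\in G$ be a meridian of $y=h$ in a general fibre of $S\to B$.

\begin{lem}\label{lem:dec}
Let the tower be adapted to $h\in V'\cup\{\infty\}$. Let $D_h$ be the group of those $g\in\pi_1Y$ which commute with $m_h$ and have the same image in $\pi_1(\Aff^1-C)$ under $\rho_h$ and under $t$. Then $D_h$ is the centraliser of $m_h$ in $G$, and it is an extension of $\pi_1B$ by $\langle m_h\rangle$.
\end{lem}

\begin{proof}
The centraliser of $m_h$ in $G$ lies in $D_h$. It maps onto $\pi_1B$, as it contains the loops in $S$ running alongside $y=h$. So it suffices to show that any $g\in D_h$ with trivial image in $\pi_1B$ lies in $\langle m_h\rangle$.

The image of $g$ in $F$ commutes with that of $m_h$. By (F1), after dividing by a power of $m_h$, we have $g\in N$. As $y\to h$, the component of the stable limit of $\cA_2\cup\{z\}$ carrying $z=ty$ is the $\rho_h$-line, and its other special points are $C\cup\{\infty\}$. By (F3), $\rho_h$ is injective on the centraliser of $m_h$ in $N$. Since $\rho_h(g)=1$, we get $g=1$.
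\end{proof}

\begin{lem}\label{lem:S}
Let $w,w'$ be $K$-points of $S$ in general fibres of $S\to B$. Then $e$ preserves the set of paths from $w$ to $w'$ in $Y$ which come from $S$.
\end{lem}

\begin{proof}
The fibre of $S$ over a $K$-point of $B$ is the complement of finitely many $K$-points in the $y$-line. On it, $\cA_2\cup\{ty\}$ is a family of lines over $K$. So the inclusion of this fibre in $Y$ commutes with $e$.

The map $\rho_0=z/y$ also commutes with $e$. Indeed, a family of lines $\{\kappa_it\}$ over $K$ is equivariant and constant in moduli, so the marking is invariant under scaling. Moreover, $C\cup\{\rho_0\}$ is a rescaling of the equivariant family $Cy\cup\{z\}$.

The map $S\to B$ is smooth and surjective with connected fibres. So the kernel of $\pi_1S\to\pi_1B$ is the image of the fundamental group of a general fibre. It therefore suffices to treat a path $\gamma$ in $S$ which conjugates a meridian $m_0$ at $w$ to a meridian $m_0'$ at $w'$. As lifts fix cusps, there are loops $g,g'$ in the two fibres of $S$ with $em_0=gm_0^\chi g^{-1}$ and $em_0'=g'(m_0')^\chi g'^{-1}$. The path $g'^{-1}(e\gamma)g$ conjugates $m_0$ to $m_0'$, and has the same image under $\rho_0$ and $t$. So it differs from $\gamma$ by an element of $D_0\subset G$.
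\end{proof}

Let $\Theta$ be the set of automorphisms $\Inn(g)\circ e$ of $\pi_1(Y,w)$ with $g\in G$. We move it to other base points along paths in $S$. By Lemma \ref{lem:S}, it does not depend on $w$, and its elements preserve $G$. The set $\Theta$ of a larger tower induces that of a smaller one.

Each $\theta\in\Theta$ induces automorphisms of $N$, $F$ and $\pi_1B$ which are given by lifts of $\sigma$. It acts on $(\pi_1Y)^{\mathrm{ab}}$ by $\chi$. Indeed, this group is detected by the winding numbers of the functions $t-c$, $y-a$ and $z-a$, which are cross-ratios in equivariant families.

\subsection{The curve $y=t^d$}

Let $\mu\in G$ be a meridian of the curve $y=t^d$, and let $\bar\mu$ be its image in $F$. We first study this curve near the cusps of $B$.

For $c\in A$, let $T_c\in G$ be a small loop of $t$ around $c$ along which $(y-t^d)/(t-c)^d$ is a small general constant. Let $T_\infty\in G$ be a small loop of $t$ around $\infty$ along which $y-t^d$ is a small non-zero constant. In the next lemma, $T_c$ and $\mu$ are based at a common point near the cusp in question.

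\begin{lem}\label{lem:local}
For each $c\in A$, some $\theta\in\Theta$ raises $T_c$ and $\bar\mu$ to the power $\chi$. Moreover, some $\theta\in\Theta$ raises $T_\infty$ and $\mu$ to the power $\chi$.
\end{lem}

\begin{proof}
Let $c\in A$. Put $h=t^d-(t-c)^d\in V'$ and $\eta=(y-h)/(t-c)^d$, so that our curve is $\eta=1$. It suffices to prove the assertion for a larger tower, so we may assume that the tower is adapted to $h$.

A non-zero polynomial of degree at most $d$ vanishes to order at most $d$ at $c$. Hence, among the curves $y=v$ and $(t-\kappa)y=v$ with $v\in V$ and $\kappa\in K$, the only components passing through $t=c$, $\eta=0$ are the two axes. Near this point $S$ is therefore a product of two punctured discs, with commuting loops $m_h$ and $T_c$.

As $e$ fixes the cusps of a general fibre of $S$ over $K$, some $\theta\in\Theta$ normalises $\langle m_h\rangle$, and hence $D_h$. Modifying $\theta$ by an element of $D_h$, we may assume that it normalises the image of $\langle T_c\rangle$ in $\pi_1B$. By Lemma \ref{lem:dec} it then normalises $\langle m_h,T_c\rangle$. This group injects into the abelianisation, so $\theta(T_c)=T_c^\chi$.

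Now $\theta$ preserves the centraliser $F_c$ of $T_c$ in $F$. By (F3), this is the fundamental group of a large punctured disc in the $\eta$-line. It contains $\bar\mu$ and is a retract of $F$. So $\theta(\bar\mu)$ and $\bar\mu^\chi$, being conjugate in $F$, are conjugate in $F_c$. Every element of $F_c$ lifts to an element of $G$ commuting with $T_c$: use loops in $\eta$ avoiding the finitely many points at which the curves removed from $X$ meet $t=c$. Modifying $\theta$ by such an element proves the first assertion.

At infinity, put $\eta=y/t^d$. Let $T$ be the loop of $t$ around $\infty$ with $\eta$ a large constant. The same argument with $D_\infty$ gives $\theta\in\Theta$ with $\theta(T)=T^\chi$.

Let $r>0$ be small and $R$ large. On the region $\Omega\subset X$ given by $|t|>R$ and $|\eta|>r$, the function $ty$ is much larger than all elements of $\cA_2$. So $\Omega\subset S$, and $\pi_1\Omega$ commutes with an inertia group $I\subset N$ of type $\infty$. By (F3), $I$ is the centraliser of $T$ in $N$. Hence $\theta$ normalises $I$.

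The circle $|\eta|=r$ encloses the elements of $\cA_1$ of degree less than $d$. It is a curve of the multitwist by which $T$ acts on $\cA_1\cup\{y\}$. By Lemma \ref{lem:twist}(a) and (F3), $\theta$ preserves the fundamental group of its exterior, which is a retract of $F$ containing $\bar\mu$. After modifying $\theta$ by a loop in a fibre of $\Omega$, it normalises $\langle\bar\mu\rangle$, as well as $I$ and the inertia group at $\infty$ in $\pi_1B$.

Consider the elements of $\pi_1Y$ which commute with $I$, commute with $\bar\mu$ in $\pi_1X$, and map into that inertia group of $\pi_1B$. By (F1) they form the abelian group $\langle I,\mu,T_\infty\rangle$. It is normalised by $\theta$ and injects into the abelianisation. So $\theta$ acts on it by $\chi$.
\end{proof}

\subsection{A residue formula}

The curves $y=t^d$ and $ty=\lambda$ meet transversally in the points $p_j=(\alpha_j,\alpha_j^d)$. By counting dimensions, the functions in $V+Ky+Kty$ vanishing at $p_j$ are the $K$-linear combinations of $y-t^d$ and $ty-\lambda$. In these two coordinates, $S$ is near $p_j$ the complement of finitely many lines through the origin. Let $\omega_j\in G$ be the central loop given by scalar multiplication, and let $\nu_j\in G_0$ be a local meridian of $ty=\lambda$.

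\begin{lem}\label{lem:residue}
There are $\theta\in\Theta$ and $j$ such that $\theta(\omega_1)=\omega_j^\chi$.
\end{lem}

\begin{proof}
Let $X^*\subset X$ be the tube around $y=t^d$ on which $|y-t^d|<|a-t^d|$ for all $a\in\cA_1-\{t^d\}$. Its fundamental group $D\cong\langle\bar\mu\rangle\times\pi_1B$ is the normaliser of $\langle\bar\mu\rangle$ in $\pi_1X$. Let $G'\subset G$ be the preimage of $D$. We join all the loops $\mu,T_c,\omega_j,\nu_j$ to a base point inside $X^*\cap S$. Then they lie in $G'$, and each $\omega_j$ maps to $\bar\mu$.

Fix $\theta\in\Theta$ normalising $\langle\bar\mu\rangle$. Any two such automorphisms differ by an element of $G'$. So Lemma \ref{lem:local} gives
\begin{equation}\label{eq:conj}
\theta(\mu)\sim\mu^\chi,\qquad\theta(T_c)\sim T_c^\chi\quad(c\in A\cup\{\infty\}),
\end{equation}
where $\sim$ denotes conjugacy in $G'$.

\emph{Step 1: the transfer.} Fix a prime $\ell$ and an open characteristic subgroup $U\subset\pi_1Y$. The group $N\cap U$ defines a finite cover of the fibre. Let $\mathcal C$ be the finite set of its cusps of type $\lambda$, and put
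\[M=\QQ_\ell[G'\backslash\mathcal C]\Big/\QQ_\ell\sum_{x\in\mathcal C}[x].\]
Compose the transfer $G_0\to(G_0\cap U)^{\mathrm{ab}}$ with the map to $H_1(N\cap U,\QQ_\ell)$. An inertia generator $g\in G_0$, of order $r$ modulo $U$, goes to a sum of $[G_0:G_0\cap U]/r$ conjugates of $g^r$ under $G_0$. Each of these is a loop around a cusp of the cover. By \eqref{eq:G0}, the whole image lies in the span of such loops. The only relation among them is that their sum is zero. Keeping only the cusps of type $\lambda$, we obtain a homomorphism
\[\eps:G_0\to M.\]
It kills the inertia groups of other types. It sends an inertia generator of type $\lambda$ at the cusp $x\in\mathcal C$ to $n[x]$, for a positive integer $n$ depending only on $U$. It is invariant under conjugation by $G'$, and $\eps\circ\theta=\chi\,\theta\circ\eps$.

\emph{Step 2: the residue is invariant.} The surjection $G'\to D$ has a section sending $\bar\mu$ to $\mu$, since free generators of $\pi_1B$ lift to loops running alongside $y=t^d$. So $\eps$ extends to a homomorphism $\tilde\eps:G'\to M$ with $\tilde\eps(\mu)=0$. Two such extensions differ by a homomorphism on $\pi_1B$. As the $T_c$ have sum zero in $(\pi_1B)^{\mathrm{ab}}$, the element
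\[\mathrm{Res}=\sum_{c\in A\cup\{\infty\}}\tilde\eps(T_c)\in M\]
is independent of the extension. By \eqref{eq:conj}, the map $\chi^{-1}\theta^{-1}\circ\tilde\eps\circ\theta$ is another such extension, and it gives the sum $\theta^{-1}(\mathrm{Res})$. Hence $\theta(\mathrm{Res})=\mathrm{Res}$.

\emph{Step 3: computing the residue.} Let $R$ be large, and let $\delta$ be general and very small. Consider the curve
\[y=t^d+\delta\prod_{c\in A}(t-c)^d,\qquad |t|\leq R,\quad t\notin A.\]
It lies in $X^*$. Its small loop around $c\in A$ is $T_c$, and its outer boundary is $T_\infty$ times a power of $\mu$. It meets $ty=\lambda$ once near each $p_j$, transversally, and nowhere else. The loops around its other points outside $S$ lie in inertia groups of other types. Apply $\tilde\eps$ to the relation among all these boundary loops. If $x_j\in\mathcal C$ is the cusp defined by $\nu_j$, we get
\[\mathrm{Res}=-n\sum_j[x_j].\]
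By Step 2, $\sum_j[\theta x_j]-\sum_j[x_j]$ is a multiple of $\sum_{x\in\mathcal C}[x]$ in $\QQ_\ell[G'\backslash\mathcal C]$. It has degree zero, so it vanishes. Therefore $\theta x_1\in G'x_j$ for some $j$.

\emph{Step 4: passing to the limit.} As $U$ shrinks, one $j$ works for all $U$. By compactness of $G'$, we can modify $\theta$ by an element of $G'$ so that $\theta\langle\nu_1\rangle=\langle\nu_j\rangle$. Then $\theta(\omega_1)\omega_j^{-\chi}$ lies in $N$ and commutes with $\nu_j$. By (F1) it is a power of $\nu_j$. The winding number of $z-\lambda$ along it is $\chi-\chi=0$, so it is trivial.
\end{proof}

\subsection{Proof of Theorem \ref{thm:root}}

Let $\cL_1$ be a finite subset of $(L+Ks)\cup\{\alpha s\}$ containing $\alpha s$. By Remark \ref{rem:compact} and Corollary \ref{cor:poly}(b), it suffices to show that $\cL_1$ is $\tau\sigma$-stable for some $\tau\in\GQ$. Let $\cL_j$ be its conjugate under $\alpha\mapsto\alpha_j$.

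Evaluation at $p_1$ maps $V'+Ky$ onto $L$. So we may write the other lines of $\cL_1$ as $\kappa_is+(\alpha-\kappa_i)h_i(p_1)$, with $\kappa_i\in K$ and $h_i\in V'+Ky$. Put
\[\cF=\{ts\}\cup\{\kappa_is+(t-\kappa_i)h_i\}.\]
At $p_j$ this specialises to $\cL_j$. The first line crosses the others at $s=h_i$, and the remaining crossings lie in $V+Ky+Kty$. Writing $z$ for $ty$, let $\cA_3\subset V+Ky+Kz$ consist of $0$, $1$ and all crossings. Choose the tower so that $\cA_3$ is an equivariant family on $Y$ and $A$ contains all $\kappa_i$. Then $\cF$ is a family on $S[\cA_3]$.

Let $w$ be a $K$-point as in Lemma \ref{lem:S}, and let $\theta=\Inn(g)\circ e$ and $j$ be given by Lemma \ref{lem:residue}. Let $\Phi$ be the fundamental group of the fibre of $S[\cA_3]$ over $w$, based at a $K$-point. Lift $g$ to $\tilde g\in\pi_1(S[\cA_3])$, and let $\beta=\Inn(\tilde g)\circ e$ act on $\Phi$. On this fibre $\cF$ consists of lines over $K$, so it is equivariant there. Hence $\cF$ intertwines $\beta$ with the lift $\cF(\tilde g)e$ of $\sigma$.

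The loop $\omega_j$ acts on $\cA_3$ as the product of the twists around the clusters of elements with equal value at $p_j$. Let $\Phi_j\subset\Phi$ be the fundamental group of the complement of the corresponding discs. The outer class of $\beta$ is given by the lift $\cA_3(g)e$, which conjugates $\cA_3(\omega_1)$ to $\cA_3(\omega_j)^\chi$. The partition into clusters does not depend on $j$, so the two multicurves differ by a pure mapping class. Lemma \ref{lem:twist}(b) now shows that $\beta(\Phi_1)$ is conjugate to $\Phi_j$.

Near $p_j$ and outside the discs, $\cF$ is isotopic to $\cL_j$. So $\cF(\Phi_j)$ is conjugate to $\Mon(\cL_j)$, and likewise for $p_1$. Thus a lift of $\sigma$ carries $\Mon(\cL_1)$ to $\Mon(\cL_j)$. Since $\cL_1$ and $\cL_j$ are Galois conjugate, a lift of some $\tau\in\GQ$ carries $\Mon(\cL_j)$ back to $\Mon(\cL_1)$. Their product is a lift of $\tau\sigma$ normalising $\Mon(\cL_1)$. \qed

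\section{Belyi's algorithm: proof of Theorem \ref{thm:intro}}

We know that $\GQ\subset\GT$. By Theorem \ref{thm:Q}, every $\sigma\in\GT$ satisfies condition (2) below. Theorem \ref{thm:intro} is therefore a consequence of the following result.

\begin{thm}
For $\sigma\in\GT$, the following are equivalent:
\begin{enumerate}
\item $\sigma$ lies in $\GQ$;
\item $\QQ+\QQ t$ is $\tau\sigma$-stable for some $\tau\in\GQ$;
\item $\Qbar+\Qbar t$ is $\tau\sigma$-stable for some $\tau\in\GQ$;
\item $\Qbar[t]$ is $\tau\sigma$-stable for some $\tau\in\GQ$.
\end{enumerate}
\end{thm}

\begin{proof}
For $(1)\implies(2)$, take $\tau=\sigma^{-1}$.

Assume (2). By Remark \ref{rem:compact} and Zorn's lemma, there is a maximal field $K\subset\Qbar$ such that $K+Kt$ is $\tau\sigma$-stable for some $\tau$. If $K\neq\Qbar$, then Theorem \ref{thm:root} applies to a proper extension of $K$ of least degree, which contradicts maximality. This proves (3).

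Corollary \ref{cor:poly}(a) gives $(3)\implies(4)$.

For $(4)\implies(1)$, we assume that $\Qbar[t]$ is $\sigma$-stable and show that $\sigma=1$. Let $e$ be the marking over $\Qbar$ given by Lemma \ref{lem:marking}. Take a connected finite \'etale cover of $\PP^1-\{0,1,\infty\}$. Over a dense open set it is given by $P_0(t,y)=0$, where $P_0\in\Qbar[t][y]$ is monic of some degree $n$.

We run the first step of Belyi's algorithm over $\Qbar[t]$; compare \cite{Par}. Let $P_{i+1}$ be the monic polynomial of degree $n-i-1$ whose roots are the critical values of $P_i$, and put $f=P_{n-1}\circ\dots\circ P_0$. The finite critical values of $f$ lie in $\Qbar[t]$, and so does its value on the curve $P_0=0$. Let $\cA\subset\Qbar[t]$ consist of these values together with $0$ and $1$. Choose $c\in\Qbar$ with $f(t,c)\notin\cA$. Let $B\subset\Aff^1-\{0,1\}$ be a dense open set on which $\cA\cup\{f(t,c)\}$ is a family and $P_0$ is separable. Then
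\[f:X=\{(t,y):t\in B,\ f(t,y)\notin\cA(t)\}\longrightarrow B[\cA]\]
is finite \'etale.

Every path between $\Qbar$-points of $X$ is a product of paths in fibres of $X\to B$ and a path in the section $y=c$. On each such fibre, and on the section, $\cA\cup\{f\}$ is a family of polynomials in one variable, and so is equivariant. Hence $e$ takes the image in $B[\cA]$ of a path in $X$ to the image of a path in $X$ with the same ends. In other words, $e$ acts on the paths of $X$, compatibly with its actions on $B$ and on the fibres.

A path in $X$ over a path $\gamma$ in $B$ carries the cusps of one fibre to those of the other, by transport along $\gamma$. Since $e$ fixes the cusps of every fibre, $\gamma$ and $e\gamma$ transport them in the same way. These cusps include the roots of $P_0$. So $\gamma$ and $e\gamma$ have the same monodromy on the given cover.

It follows that $\sigma$ induces an inner automorphism of every finite characteristic quotient of $\widehat F_2$. By compactness, $\sigma$ is trivial in $\Out(\widehat F_2)$.
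\end{proof}

\begin{rem}
The proof uses elliptic covers of all levels, and the covers produced by Belyi's algorithm. It therefore needs the full profinite fundamental groups, and makes no assertion about the pro-$\ell$ Grothendieck--Teichm\"uller group.
\end{rem}

\end{document}
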